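\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title[General Hessian quotient equations]{Pogorelov type interior $C^2$ estimate for general Hessian quotient equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a Pogorelov type interior $C^2$ estimate for admissible solutions of $\frac{\sigma_k}{\sigma_l}(D^2u)=f$ in the whole range $0\le l<k\le n$. The solution need not be convex, and only first derivatives of $f$ enter the bound. For $l\ge1$, the bound cannot be polynomial and no H\"older norm of $f$ suffices. It follows that viscosity solutions with positive Lipschitz $f$ are classical when $k-l\le 2$, and also when $k-l\ge3$ if $u\in C^{1,\alpha}$ with $\alpha>1-\frac{2}{k-l}$ or $u\in W^{2,p}$ with $p\ge\frac{(k-1)(k-l)}{2}$. Neither exponent can be lowered.
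\end{abstract}

\maketitle

\section{Introduction}

Interior second derivative estimates for the Monge-Amp\`ere equation come in two forms. In the plane, Heinz \cite{H} bounded $D^2u$ without any boundary condition. Pogorelov \cite{P} showed that this is impossible in higher dimensions, and that a bound is restored when $u$ is constant on the boundary. The first form is called a \textit{pure interior} estimate, and the second a \textit{Pogorelov type} estimate.

Chou and Wang \cite{CW} carried the second form over to the Hessian equation $\sigma_k(D^2u)=f$. If $f\in C^{1,1}$, and $w$ is a $k$-convex function which lies above $u$ and agrees with it on the boundary, then
\begin{equation}\label{power}
(w-u)^4|D^2u|\le C.
\end{equation}

This paper is concerned with the Hessian quotient equation
\begin{equation}\label{eqn}
\frac{\sigma_k}{\sigma_l}\left(D^2u\right)=f(x,u,Du),\qquad 0\le l<k\le n,\quad k\ge 2.
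\end{equation}
For $l\ge1$ the classical argument breaks down, see \cite{SUW}. Lu and Tsai \cite{LT} obtained a Pogorelov type estimate for $k=n$, where solutions are convex and the Legendre transform is available. Qiu and Yan \cite{QY} proved \eqref{power} for $k-l=1$, $f=1$ and one specially constructed $w$, and showed by a four-dimensional example that a bound of this form fails in general. For $k-l\le2$ there are pure interior estimates, recalled below. In the remaining range, $k-l\ge3$ and $1\le l<k<n$, we know of no Pogorelov type estimate, even for convex $u$ and constant $f$. Our main theorem covers every pair $(k,l)$.

\begin{defi}
Let $\Gamma_k$ be the cone of vectors, or of symmetric matrices, on which $\sigma_1,\dots,\sigma_k$ are positive. A $C^2$ function $u$ is \textit{admissible} if $D^2u\in\Gamma_k$ everywhere.
\end{defi}

Given a solution $u$ in $\Omega$, we fix $M\ge1$ with $|u|\le M$ and $|Du|\le M$, and we put $K_M=\overline\Omega\times[-M,M]\times\overline B_M$.

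\begin{theo}\label{main}
Let $\Omega\subset\mathbb R^n$ be a bounded domain. Let $f\in C^1(\overline\Omega\times\mathbb R\times\mathbb R^n)$ be positive, with $f^{\frac1{k-l}}$ convex in the gradient variable. Let $u\in C^3(\Omega)\cap C^{0,1}(\overline\Omega)$ be an admissible solution of \eqref{eqn}. Suppose that $w\in C^2(\Omega)\cap C^{0,1}(\overline\Omega)$ satisfies $D^2w\in\overline\Gamma_k$ in $\Omega$ and $w\le u$ on $\partial\Omega$. Then
\begin{equation}\label{mainest}
|D^2u|\le \exp\left(\frac{C}{w-u}\right)\quad\text{in }\{w>u\},
\end{equation}
where $C$ depends only on $n$, $k$, $M$, $\|w\|_{C^{0,1}(\overline\Omega)}$, $\min_{K_M}f$ and $\|f\|_{C^1(K_M)}$.
\end{theo}

\begin{rema}
\begin{enumerate}
\item For $k=n$ and constant $w$, this gives \cite[Theorem 1.2]{LT} on the whole of each smaller section. The $C^{1,1}$ norm of $f$ is replaced by its $C^1$ norm, and the diameter does not appear.
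\item For every $1\le l<k\le n$, the hypotheses on $f$ are needed. The $C^1$ norm cannot be replaced by a $C^\alpha$ norm with $\alpha<1$, and convexity in the gradient cannot be dropped. See Section \ref{examples}.
\item For the same pairs, Section \ref{examples} gives convex solutions with constant $f$ and uniformly bounded data for which $|D^2u|\ge\exp\left(\frac12(w-u)^{-1/2}\right)$ at points where $w-u\to0$. So the best power of $(w-u)^{-1}$ inside the exponential lies between $\frac12$ and $1$. We have not determined it.
\end{enumerate}
\end{rema}

When $k-l\le2$, the same proof needs no comparison function.

\begin{theo}\label{pure}
Let $k-l\le2$, and let $f$ and $u$ be as in Theorem \ref{main} with $\Omega=B_1$. Then
\[
\sup_{B_{1/2}}|D^2u|\le \exp\left(CM^2\right),
\]
where $C$ depends only on $n$, $k$, $\min_{K_M}f$ and $\|f\|_{C^1(K_M)}$.
\end{theo}

We apply these estimates to weak solutions of
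\begin{equation}\label{visc}
\frac{\sigma_k}{\sigma_l}\left(D^2u\right)=f(x)\quad\text{in }\Omega .
\end{equation}

\begin{defi}
A function $u\in C^0(\Omega)$ is a \textit{viscosity solution} of \eqref{visc} if the following holds whenever $\varphi$ is $C^2$ near $x_0\in\Omega$ and $D^2\varphi(x_0)\in\Gamma_k$. If $u-\varphi$ has a local maximum at $x_0$, then $\frac{\sigma_k}{\sigma_l}(D^2\varphi(x_0))\ge f(x_0)$. If it has a local minimum at $x_0$, then the reverse inequality holds.
\end{defi}

\begin{theo}\label{reg}
Let $\Omega$ be a bounded domain, let $f\in C^{0,1}(\overline\Omega)$ be positive, and let $u$ be a bounded viscosity solution of \eqref{visc}. Assume one of the following:
\begin{enumerate}
\item $k-l\le2$;
\item $k-l\ge3$ and $u\in C^{1,\alpha}(\overline\Omega)$ for some $\alpha>1-\frac2{k-l}$;
\item $k-l\ge3$ and $u\in W^{2,p}(\Omega)$ for some $p\ge\frac{(k-1)(k-l)}2$.
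\end{enumerate}
Then $u\in C^{2,\beta}(\overline{\Omega'})$ for all $0<\beta<1$ and $\Omega'\Subset\Omega$. Its norm is bounded in terms of $n$, $k$, $\beta$, $\Omega'$, $\Omega$, $\min f$, $\|f\|_{C^{0,1}}$, $\|u\|_{L^\infty}$, and the exponent and norm in $(2)$ or $(3)$. If $f\in C^{1,1}$, then $u\in C^{3,\beta}_{\rm loc}(\Omega)$.
\end{theo}

\begin{rema}
Both exponents are sharp for all $k$ and $l$, by the examples of Urbas \cite{U90} and Lu \cite{Lu}. For $k=n$ and $f\in C^{1,1}$, cases (2) and (3) are due to Lu and Tsai \cite{LT}, following Urbas \cite{U88} and Collins and Mooney \cite{CM}. For $l=0$, criteria of this kind go back to Urbas \cite{U01}, and have been studied recently by Lyu \cite{Lyu} and by Jin, Liu and Zhang \cite{JLZ}. What we claim as new in Theorem \ref{reg} concerns $l\ge1$.
\end{rema}

As explained in \cite{LT}, the difficulty for quotient equations is that $\sum_iF^{ii}$ and $\sum_iF^{ii}u_{ii}^2$ may stay bounded while the largest eigenvalue tends to infinity. The usual test functions then produce nothing that can absorb the error from the cutoff. We look instead at finite increments, through the function
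\[
Z(x,h)=u(x+h)-u(x)-Du(x)\cdot h-\omega\big(|h|,\psi(x)\big),
\]
where $\psi$ is a multiple of $w-u$. At a positive maximum, write $h=te$ with $|e|=1$. Then $e$ is almost an eigenvector of $D^2u(x)$ with eigenvalue $\omega_t/t$, whereas $u_{ee}(x+h)\le\omega_{tt}$. This mismatch yields a positive term of size $1/\omega_{tt}-t/\omega_t$. For $\omega=\kappa t\log(1+Kt)$, that term is at least a multiple of $t/\kappa$. The errors from the cutoff and from $f$ are of order $t$, so a small $\kappa$ defeats them. Reflection in the direction $e$ takes care of the gradient of the cutoff. The equation is differentiated only once.

Functions like $Z$, with quadratic $\omega$, come from the noncollapsing estimates of Andrews \cite{A} and Andrews, Langford and McCoy \cite{ALM}. Reflection combined with a concave modulus is the idea of Ishii and Lions \cite{IL}. Hung, Liu and Trudinger have recently used two-point and three-point maximum principles to prove interior estimates for the $\sigma_2$ and Monge-Amp\`ere equations, see \cite{HLT} and their earlier work cited there. Our separate treatment of very negative eigenvalues is in the spirit of \cite{CW}.

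\medskip

Theorem \ref{pure} should be compared with the known pure interior estimates. These fail for $k-l\ge3$ \cite{P,U90,Lu}. For $\sigma_2=1$, they were proved by Warren and Yuan \cite{WY} for $n=3$, by Shankar and Yuan \cite{SY} for $n=4$, and by Li and Wu \cite{LW1} for all $n$. Rougher right-hand sides for $\sigma_2$ are treated in \cite{CZZ,HLT}. For quotients with $k-l\le 2$ and variable $f$, estimates were obtained by Lu \cite{Lu} for $k=n$, by Li and Wu \cite{LW2} for convex solutions, and by Dong and Zhang \cite{DZ} for semiconvex solutions with $f\in C^2$. Ji and Liang \cite{JL} allowed Lipschitz $f$ for semiconvex solutions of $\sigma_2/\sigma_1=f$. Fung considered gradient dependence for convex solutions and noted that it needs a structure condition; see the account in \cite{Liu}. For general admissible solutions with $f=1$, the estimate is due to Qiu and Yan \cite{QY} and Li and Wu \cite{LW3}. Theorem \ref{pure} removes semiconvexity and constancy of $f$ at the same time, and its bound is explicit.

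\medskip

Section 2 collects background material and Section 3 contains three key lemmas. The two-point estimate is proved in Section 4, and Theorems \ref{main} and \ref{pure} are deduced from it in Section 5. Section 6 constructs comparison functions for viscosity solutions, and Section 7 proves Theorem \ref{reg}. The examples are in Section 8.

\section{Preliminaries}

Throughout the paper,
\[
m=k-l,\qquad F=\left(\frac{\sigma_k}{\sigma_l}\right)^{1/m},\qquad g=f^{1/m},
\]
so that the equation reads $F(D^2u)=g$.

\subsection{The Hessian quotient operator}

We set $\sigma_0=1$, and $\sigma_j=0$ if $j<0$ or if $j$ exceeds the number of variables. We write $(\lambda|i)$ and $(\lambda|ij)$ for $\lambda$ with the indicated entries removed.

The following facts are standard \cite{CNS,T}. The cone $\Gamma_k$ is open and convex, and it is preserved by adding a nonnegative matrix. If $\lambda\in\Gamma_k$, then $(\lambda|i)\in\Gamma_{k-1}$. On $\Gamma_k$ the operator $F$ is elliptic, concave and homogeneous of degree one, and it tends to zero at $\partial\Gamma_k$. Hence, with $F^{ij}=\partial F/\partial A_{ij}$ and $A,B\in\Gamma_k$,
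\begin{equation}\label{conc}
F(A+B)\ge F(A)+F(B),\qquad \sum_{i,j}F^{ij}(A)B_{ij}\ge F(B),
\end{equation}
with equality if $A=B$. In particular $\sum_iF^{ii}\ge F(I)$. If $A$ is diagonal with entries $\lambda_1\ge\dots\ge\lambda_n$, then $(F^{ij})$ is diagonal, $0<F^{11}\le\dots\le F^{nn}$, and
\begin{equation}\label{Fii}
F^{ii}=\frac Fm\cdot\frac{\sigma_{k-1}(\lambda|i)\sigma_l(\lambda|i)-\sigma_k(\lambda|i)\sigma_{l-1}(\lambda|i)}{\sigma_k\sigma_l},\qquad \sum_iF^{ii}\le nF\frac{\sigma_{k-1}}{\sigma_k}.
\end{equation}
We use Newton's inequality in the following form, valid for all real vectors and all $j\ge1$:
\begin{equation}\label{newton}
\sigma_{j+1}\sigma_{j-1}\le\tfrac j{j+1}\,\sigma_j^2 .
\end{equation}

\begin{lemm}\label{q}
Let $q_j=\sigma_j/\sigma_{j-1}$, and let $\lambda=(s,\mu)\in\Gamma_k$ with $\mu\in\mathbb R^{n-1}$.
\begin{enumerate}
\item At $\lambda$, we have $q_k\le F\le q_{l+1}\le\sigma_1$ and $F^m\le q_k\sigma_1^{m-1}$.
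\item We have $s+q_j(\mu)>0$ for $1\le j\le k$. For $1\le j<k$,
\[
q_k(\mu)\le\frac jk\,q_j(\mu),\qquad q_{j+1}(\lambda)=q_j(\mu)\,\frac{s+q_{j+1}(\mu)}{s+q_j(\mu)}\le q_j(\mu).
\]
\item If $0\le\delta\le c(n)q_k(\lambda)$, then $\lambda-\delta(1,\dots,1)\in\Gamma_k$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{newton}, $jq_j$ is nonincreasing for $1\le j\le k$, both at $\lambda$ and at $\mu$. Now (1) follows from $F^m=q_{l+1}\cdots q_k$, and (2) from $\sigma_j(\lambda)=\sigma_{j-1}(\mu)(s+q_j(\mu))$. For (3), let $j\le k$. Then
\[
\sigma_j\big(\lambda-\delta(1,\dots,1)\big)=\sum_{i=0}^j\binom{n-j+i}{i}(-\delta)^i\sigma_{j-i}(\lambda),
\]
and $\sigma_{j-i}\le q_k^{-i}\sigma_j$. So the term $i=0$ dominates when $\delta/q_k$ is small.
\end{proof}

\subsection{Approximation of viscosity solutions}

We quote two results on \eqref{visc}.

\begin{lemm}[Trudinger \cite{T}]\label{dirichlet}
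Let $B$ be a ball, let $f\in C^\infty(\overline B)$ be positive and let $\varphi\in C^\infty(\partial B)$. Then \eqref{visc} has an admissible solution in $C^\infty(\overline B)$ with boundary value $\varphi$.
\end{lemm}

\begin{lemm}[Chen \cite{Chen}]\label{gradient}
Let $u\in C^3(B_{2r})$ be an admissible solution of \eqref{visc} with $f>0$. Then $\sup_{B_r}|Du|$ is bounded in terms of $n$, $k$, $r$, $\|u\|_{L^\infty}$, $\inf f$ and $\|f\|_{C^1}$.
\end{lemm}

\begin{lemm}\label{approx}
Let $u$ be a viscosity solution of \eqref{visc} with $f$ positive and Lipschitz, and let $B\Subset\Omega$ be a ball. Then $u$ is the uniform limit on $\overline B$ of smooth admissible solutions $u_j$ whose right-hand sides $f_j$ are mollifications of $f$.
\end{lemm}

\begin{proof}
Take $u_j$ from Lemma \ref{dirichlet}, with smooth boundary values converging uniformly to $u$. Put $g_j=f_j^{1/m}$, and choose $\delta_j\to0$ with $(1-\delta_j)g_j<g<(1+\delta_j)g_j$ on $\overline B$. By the definition of viscosity solution, $u-(1-\delta_j)u_j$ has no interior maximum and $u-(1+\delta_j)u_j$ has no interior minimum. Both functions tend to zero on $\partial B$. Hence $(1+\delta_j)u_j-o(1)\le u\le(1-\delta_j)u_j+o(1)$ on $\overline B$.
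\end{proof}

\section{Key lemmas}

Two algebraic properties of $F$ are proved in this section. We then introduce the modulus $\omega$.

\subsection{Negative eigenvalues}

\begin{lemm}\label{negative}
Let $\lambda\in\Gamma_k$ with $\lambda_n<0$. If $\lambda_i\le20|\lambda_n|$, then $F^{ii}\ge c(n)\sum_jF^{jj}$.
\end{lemm}

\begin{proof}
We first show that
\begin{equation}\label{neg1}
\sigma_{j-1}(\lambda|i)\ge c\,\sigma_{j-1}(\lambda),\qquad 1\le j\le k.
\end{equation}
We may take $j\ge2$. Put $Q=\sigma_{j-1}(\lambda|n)$. Then $Q=\sigma_{j-1}(\lambda)+|\lambda_n|\sigma_{j-2}(\lambda|n)\ge\sigma_{j-1}(\lambda)$, which settles $i=n$. For $i\ne n$, put $s_r=\sigma_r(\lambda|in)$ and $P=\sigma_{j-1}(\lambda|i)$, so that
\[
P=s_{j-1}+\lambda_ns_{j-2},\qquad Q=s_{j-1}+\lambda_is_{j-2}.
\]
Here $P$ and $s_{j-2}$ are positive. Thus $s_{j-1}>|\lambda_n|s_{j-2}$, and so $Q\le21s_{j-1}$. Expanding $\sigma_j(\lambda)$ and using \eqref{newton}, we find
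\[
PQ=s_{j-1}^2-s_js_{j-2}+\sigma_j(\lambda)s_{j-2}\ge\frac{s_{j-1}^2}{j}\ge\frac{Q^2}{441j}.
\]
This gives \eqref{neg1}. By \eqref{Fii}, Lemma \ref{q}(2) and \eqref{neg1},
\[
F^{ii}\ge\frac Fk\cdot\frac{\sigma_{k-1}(\lambda|i)\sigma_l(\lambda|i)}{\sigma_k\sigma_l}\ge cF\frac{\sigma_{k-1}}{\sigma_k}\ge c\sum_jF^{jj}.\qedhere
\]
\end{proof}

\subsection{Raising one eigenvalue}

For $A\in\Gamma_k$, define
\[
T(A)=\sum_iF^{ii}(A)\quad\text{if }m\le2,\qquad T(A)=1\quad\text{if }m\ge3.
\]
Then $T\ge c(n)$. Also $T\le n$ unless $m=2$, by \eqref{Fii}.

\begin{lemm}\label{gain}
Let $0<g_0\le\bar g\le g_1$, $1\le b<\Lambda$ and $\tau=\Lambda-b$. Let $P\in\Gamma_k$ satisfy $F(P)\ge\bar g$ and $P\le\Lambda I$. Suppose that $Pe=se$ for a unit vector $e$ and some $s\le b$. Then for every $A\in\Gamma_k$,
\[
\sum_{i,j}F^{ij}(A)\left(P_{ij}+\tau e_ie_j\right)\ge\bar g+c\,T(A)\frac{\tau}{b\Lambda},
\]
where $c>0$ depends only on $n$, $g_0$ and $g_1$.
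\end{lemm}

\begin{proof}
Denote the left-hand side by $S$. Let $\lambda=(s,\mu)$ and $\tilde\lambda=(s+\tau,\mu)$ be the eigenvalues of $P$ and $P+\tau e\otimes e$. Since $\sigma_j(\lambda)=\sigma_{j-1}(\mu)(s+q_j(\mu))$, we have
\[
\frac{F(\tilde\lambda)^m}{F(\lambda)^m}-1=\frac{\tau J}{s+q_k(\mu)},\qquad J=\frac{q_l(\mu)-q_k(\mu)}{s+\tau+q_l(\mu)},
\]
where $J=1$ if $l=0$. Lemma \ref{q} gives
\[
0<s+q_k(\mu)=q_k(\lambda)+s\,\frac{q_k(\lambda)}{q_{k-1}(\mu)}\le F(\lambda)+b .
\]
Next, $s+\tau\le\Lambda$ and $q_{l+1}(\tilde\lambda)\le\sigma_1(\tilde\lambda)\le n\Lambda$. For $l\ge1$, Lemma \ref{q}(2) therefore gives
\[
J\ge\frac1k\cdot\frac{q_l(\mu)}{\Lambda+q_l(\mu)}\ge\frac1k\cdot\frac{q_{l+1}(\tilde\lambda)}{\Lambda+q_{l+1}(\tilde\lambda)}\ge\frac{q_{l+1}(\tilde\lambda)}{k(n+1)\Lambda}.
\]
The last bound on $J$ holds for $l=0$ as well. As $F(\lambda)\ge g_0$ and $b\ge1$, we have $F(\lambda)^m/(F(\lambda)+b)\ge c/b$. Hence
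\begin{equation}\label{gain1}
F(\tilde\lambda)^m-F(\lambda)^m\ge c\,\frac{\tau}{b\Lambda}\,q_{l+1}(\tilde\lambda).
\end{equation}

Suppose $m\ne2$. Since $q_{l+1}(\tilde\lambda)\ge g_0$, we get $F(\tilde\lambda)^m\ge\bar g^m+c\frac\tau{b\Lambda}$. Because $\frac{\tau}{b\Lambda}\le1$ and $\bar g\le g_1$, it follows that $F(\tilde\lambda)\ge\bar g+c\frac\tau{b\Lambda}$. This suffices, since $S\ge F(\tilde\lambda)$ by \eqref{conc} and $T\le n$.

Suppose $m=2$. Besides $S\ge F(\tilde\lambda)$, we have $S\ge c\,q_k(\tilde\lambda)T(A)$ by \eqref{conc} and Lemma \ref{q}(3). Average these two bounds with weights $r$ and $1-r$, where $r=F(\lambda)/F(\tilde\lambda)<1$. This gives
\[
S\ge F(\lambda)+c(1-r)q_k(\tilde\lambda)T(A).
\]
Now $F^2=q_{l+1}q_k$, so \eqref{gain1} yields
\[
(1-r)q_k(\tilde\lambda)\ge\frac{1-r^2}2\cdot\frac{F(\tilde\lambda)^2}{q_{l+1}(\tilde\lambda)}=\frac{F(\tilde\lambda)^2-F(\lambda)^2}{2q_{l+1}(\tilde\lambda)}\ge c\,\frac\tau{b\Lambda}.\qedhere
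\]
\end{proof}

\subsection{The modulus}

Let $a\ge1$, $M\ge1$ and $N=200aM$. For $t\ge0$ and $0<\rho\le1$, define
\begin{equation}\label{omega}
\omega(t,\rho)=\frac{\rho t}{a}\log\left(1+te^{N/\rho}\right).
\end{equation}
For $t>0$ we use the notation
\begin{equation}\label{notation}
\Lambda=\frac{\omega_t}t,\quad b=\omega_{tt},\quad\tau=\Lambda-b,\quad\nu=-\frac{\omega_\rho}t,\quad\gamma=\frac{t\nu_t}{\nu},\quad\Theta=\frac{\omega_{\rho\rho}}{\nu^2}.
\end{equation}
Thus $\omega_{t\rho}=-(1+\gamma)\nu$.

\begin{lemm}\label{modulus}
Suppose that $0<t\le\rho\le1$ and $\omega(t,\rho)\le2Mt$. Then:
\begin{enumerate}
\item $b\ge1$, $\ \dfrac\tau{b\Lambda}\ge\dfrac{at}{4\rho}$, and $0<\nu\le\dfrac{200M}\rho$;
\item $\Theta\ge0$, $\ |\gamma|\le2$, and $\tau\ge N(\nu+\Theta\nu^2)$;
\item $3\tau+\frac72\gamma d-\Theta d^2\ge0$ for all $0\le d\le\frac{11}{10}\Lambda$.
\end{enumerate}
\end{lemm}

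\begin{proof}
Put $X=N/\rho\ge200$, $Y=\log(1+te^X)$ and $\theta=1-e^{-Y}\in(0,1)$. Then
\[
tY_t=\theta,\quad t\theta_t=\theta(1-\theta),\quad \rho Y_\rho=-X\theta,\quad\rho\theta_\rho=-X\theta(1-\theta).
\]
It follows that
\begin{gather*}
\Lambda=\frac\rho{at}(Y+\theta),\qquad b=\frac\rho{at}\theta(2-\theta),\qquad\tau=\frac\rho{at}(Y-\theta+\theta^2),\\
\nu=\frac{X\theta-Y}a,\qquad t\nu_t=\frac\theta a\big(X(1-\theta)-1\big),\qquad\omega_{\rho\rho}=\frac{t}{a\rho}X^2\theta(1-\theta).
\end{gather*}
We always have $\theta\le Y\le\theta/(1-\theta)$, and the hypothesis says that $Y\le X/100$. Hence $Y\le\theta(1+Y)\le X\theta/50$. Consequently,
\begin{equation}\label{mod1}
\frac{49}{50}\cdot\frac{X\theta}a\le\nu\le\frac{X\theta}a,\qquad\frac{\rho\theta}t=\rho e^{X-Y}\ge\frac NXe^{X/2}.
\end{equation}
This gives $b\ge1$ and the bounds on $\nu$. From $Y\ge\theta$ we obtain
\begin{equation}\label{mod2}
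\frac\tau\Lambda=1-\frac{\theta(2-\theta)}{Y+\theta}\ge\frac\theta2 .
\end{equation}
Together with $b\le\frac{2\rho\theta}{at}$, this completes (1).

By \eqref{mod1} and $t\le\rho$,
\[
\tau\ge\frac{\rho\theta^2}{at}\ge N\,\frac\theta a\cdot\frac{e^{X/2}}X\ge N\,\frac\theta a\,(X+X^2)\ge N(\nu+\omega_{\rho\rho}).
\]
Also $\gamma=\frac{X\theta}{X\theta-Y}\left(1-\theta-\frac1X\right)$, and the first factor lies in $[1,\frac{50}{49}]$. Thus $0.99-\theta\le\gamma\le2$, and (2) follows.

The expression in (3) is concave in $d$ and positive at $d=0$, so it is enough to check $d=\frac{11}{10}\Lambda$. By \eqref{mod1},
\[
\Lambda\Theta\le\left(\frac{50}{49}\right)^2\frac{(Y+\theta)(1-\theta)}\theta\le\left(\frac{50}{49}\right)^2(2-\theta).
\]
Using \eqref{mod2}, the value at $d=\frac{11}{10}\Lambda$, divided by $\Lambda$, is at least
\[
1.5\,\theta+3.85\,(0.99-\theta)-1.26\,(2-\theta)=1.2915-1.09\,\theta>0.\qedhere
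\]
\end{proof}

\section{A two-point estimate}

Both a priori estimates are special cases of the next statement.

\begin{prop}\label{twopoint}
Let $f$ and $u$ be as in Theorem \ref{main}, and let $D\subset\Omega$ be open. Let $\psi\in C^2(D)\cap C^0(\overline D)$ vanish on $\partial D$ and satisfy
\[
0<\psi\le1,\qquad|D\psi|\le1,\qquad\sum_{i,j}F^{ij}(D^2u)\psi_{ij}\ge-C_0T(D^2u)\qquad\text{in }D.
\]
Then $|D^2u|\le\exp(CM^2/\psi)$ in $D$, where $C$ depends only on $n$, $k$, $C_0$, $\min_{K_M}f$ and $\|f\|_{C^1(K_M)}$.
\end{prop}

\begin{proof}
The letters $c$ and $C$ denote positive constants with the stated dependence. Take $\omega$ from \eqref{omega} with $a=C_1M$, where $C_1\ge1$ is a large constant of the same kind. For $x\in D$ and $|h|\le\psi(x)/2$, put
\[
Z(x,h)=u(x+h)-u(x)-Du(x)\cdot h-\omega\big(|h|,\psi(x)\big).
\]
Since $\psi\le\operatorname{dist}(\cdot,\partial D)$, the segment from $x$ to $x+h$ lies in $D$.

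We will show that $Z\le0$. Dividing by $|h|^2$ and letting $h\to0$ then gives $D^2u\le2e^{N/\psi}I$, with $N=200C_1M^2$. As $\Delta u>0$, this implies the proposition. Assume, to the contrary, that $\sup Z>0$.

\medskip
\textbf{Step 1: the maximum point.} We have $Z\le2M|h|-\omega\le M\psi(x)$, so the supremum is attained. Clearly $Z=0$ if $h=0$. If $|h|=\rho/2$ with $\rho=\psi(x)$, then
\[
\frac{\omega}{|h|}\ge\frac1a\left(N-\rho\log\frac2\rho\right)\ge\frac{N-2}a\ge2M,
\]
and so $Z\le0$. Therefore the maximum is attained at a point $(x,h)$ with
\[
h=te,\qquad|e|=1,\qquad\rho=\psi(x),\qquad0<t<\rho/2,\qquad\omega(t,\rho)<2Mt.
\]
Lemma \ref{modulus} applies at $(t,\rho)$, and we use the notation \eqref{notation}. Put
\[
y=x+h,\qquad A=D^2u(x),\qquad B=D^2u(y).
\]
Choose an orthonormal basis $E_1,\dots,E_n$ in which $A$ is diagonal, with $\lambda_1\ge\dots\ge\lambda_n$. From now on $F^{ii}$ and $T$ are evaluated at $A$, and the derivatives of $\psi$ at $x$.

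The equations $D_hZ=0$ and $D_xZ=0$ read
\begin{equation}\label{first}
Du(y)-Du(x)=\Lambda h,\qquad Ah=Du(y)-Du(x)+t\nu D\psi .
\end{equation}
Setting $d_i=\Lambda-\lambda_i$, we deduce that
\begin{equation}\label{tilt}
\nu\psi_i=-d_ie_i,\qquad\sum_id_i^2e_i^2\le\nu^2 .
\end{equation}
The inequality $D_h^2Z\le0$ gives
\begin{equation}\label{B}
B(e,e)\le b,\qquad B\le\Lambda I .
\end{equation}

\medskip
\textbf{Step 2: the second order inequality.} For $\kappa\in\mathbb R$, differentiate $Z(x+sE_i,h+s\kappa e)$ twice at $s=0$. This gives
\begin{align*}
0\ge{}&B(E_i+\kappa e,E_i+\kappa e)-\lambda_i-h\cdot Du_{ii}(x)-2\kappa\lambda_ie_i\\
&-b\kappa^2-2\kappa\,\omega_{t\rho}\psi_i-\omega_{\rho\rho}\psi_i^2+t\nu\psi_{ii}.
\end{align*}
By \eqref{tilt}, $\omega_{\rho\rho}\psi_i^2=\Theta d_i^2e_i^2$ and $\omega_{t\rho}\psi_i=(1+\gamma)d_ie_i$. We use two values of $\kappa$, namely $0$ and $-2e_i$. For the second, $E_i+\kappa e=RE_i$, where $R=I-2e\otimes e$, and
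\[
-2\kappa\lambda_ie_i-b\kappa^2-2\kappa\,\omega_{t\rho}\psi_i=4e_i^2(\tau+\gamma d_i).
\]
Take $\frac18$ of the inequality for $\kappa=0$ and $\frac78$ of the one for $\kappa=-2e_i$. Multiply by $F^{ii}$ and sum over $i$. Let $G=g(\cdot,u,Du)=F(D^2u)$. Then $\sum_iF^{ii}\lambda_i=G(x)$ and $\sum_iF^{ii}Du_{ii}(x)=DG(x)$. We arrive at
\begin{equation}\label{second}
\begin{split}
0\ge{}&\sum_iF^{ii}\left(\tfrac34RBR+\tfrac14P\right)_{ii}-G(x)-h\cdot DG(x)-C_0t\nu T\\
&+\sum_iF^{ii}e_i^2\left(\tfrac72\tau+\tfrac72\gamma d_i-\Theta d_i^2\right),
\end{split}
\end{equation}
where $P=\frac12(B+RBR)$.

By \eqref{conc}, $\sum_iF^{ii}(RBR)_{ii}\ge F(B)=G(y)$. By concavity, $P\in\Gamma_k$ and $F(P)\ge G(y)$. Moreover, $Pe=B(e,e)e$. In view of \eqref{B}, Lemma \ref{gain} and Lemma \ref{modulus}(1) give
\begin{equation}\label{usegain}
\sum_iF^{ii}P_{ii}\ge G(y)+cT\,\frac{at}\rho-\tau\sum_iF^{ii}e_i^2 .
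\end{equation}
Next, let $g_p$ be the derivative of $g$ in the gradient variable at $(x,u(x),Du(x))$. Convexity and the $C^1$ bound on $g$ give
\[
G(y)-G(x)\ge g_p\cdot\big(Du(y)-Du(x)\big)-CMt,\qquad h\cdot DG(x)\le g_p\cdot Ah+CMt .
\]
Hence, by \eqref{first} and Lemma \ref{modulus}(1),
\begin{equation}\label{rhs}
G(y)-G(x)-h\cdot DG(x)\ge-Ct(M+\nu)\ge-\frac{CMt}\rho .
\end{equation}
Insert \eqref{usegain} and \eqref{rhs} into \eqref{second}. Using $T\ge c$ and $\nu\le200M/\rho$, we get
\begin{equation}\label{almost}
0\ge\frac{Tt}\rho\,(ca-CM)+\Sigma,\qquad\Sigma=\sum_iF^{ii}e_i^2\left(\tfrac{13}4\tau+\tfrac72\gamma d_i-\Theta d_i^2\right).
\end{equation}
Here $c$ and $C$ do not depend on $C_1$.

\medskip
\textbf{Step 3: $\Sigma\ge0$.} Put $\mathcal E=\sum_iF^{ii}e_i^2$ and $\phi(d)=7|d|+\Theta d^2$. By \eqref{tilt}, the Cauchy-Schwarz inequality and Lemma \ref{modulus}(2), we have $\frac72\gamma d_i-\Theta d_i^2\ge-\phi(d_i)$ and
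\begin{equation}\label{small}
\sum_ie_i^2\phi(d_i)\le7\nu+\Theta\nu^2\le\frac{7\tau}N .
\end{equation}

\textit{Case 1: $\lambda_n\ge-\Lambda/10$.} Then $d_i\le\frac{11}{10}\Lambda$ for all $i$, and Lemma \ref{modulus}(3) applies to every index with $d_i\ge0$. With $d_i^-=\max\{\lambda_i-\Lambda,0\}$, it follows that
\[
\Sigma\ge\frac\tau4\mathcal E-\sum_ie_i^2F^{ii}\phi(d_i^-).
\]
The sequence $F^{ii}$ is nondecreasing, the sequence $\phi(d_i^-)$ is nonincreasing, and $\sum_ie_i^2=1$. Chebyshev's sum inequality and \eqref{small} give
\[
\sum_ie_i^2F^{ii}\phi(d_i^-)\le\mathcal E\sum_ie_i^2\phi(d_i^-)\le\frac{7\tau}N\mathcal E .
\]
Since $N\ge200$, we obtain $\Sigma\ge0$.

\textit{Case 2: $\lambda_n<-\Lambda/10$.} By \eqref{tilt} and $\Lambda\ge\tau\ge N\nu$,
\[
\sum_{\lambda_i>2\Lambda}e_i^2\le\frac{\nu^2}{\Lambda^2}\le\frac12 .
\]
Lemma \ref{negative} applies to all the other indices, so $\mathcal E\ge c(n)\sum_jF^{jj}$. By \eqref{small},
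\[
\Sigma\ge3\tau\mathcal E-\frac{7\tau}N\sum_jF^{jj}\ge0,
\]
provided $C_1$ is large.

\medskip
In both cases \eqref{almost} gives $ca\le CM$. This is false once $C_1>C/c$. Therefore $Z\le0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{pure}}

It remains to choose the cutoff in Proposition \ref{twopoint}.

\begin{proof}[Proof of Theorem \ref{main}]
Take $D=\{x\in\Omega:w>u\}$ and $\psi=(w-u)/M'$, where $M'=M+\|w\|_{C^{0,1}(\overline\Omega)}$. Then $0<\psi\le1$ and $|D\psi|\le1$ in $D$, and $\psi=0$ on $\partial D$. By \eqref{conc},
\[
\sum_{i,j}F^{ij}w_{ij}\ge0,\qquad\sum_{i,j}F^{ij}u_{ij}=g .
\]
Thus $\sum_{i,j}F^{ij}\psi_{ij}\ge-\max_{K_M}g\ge-C_0T$, and Proposition \ref{twopoint} gives \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
Take $D=B_1$ and $\psi=\frac12(1-|x|^2)$. Since $m\le2$, we have $\sum_{i,j}F^{ij}\psi_{ij}=-T$. So Proposition \ref{twopoint} applies with $C_0=1$.
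\end{proof}

\section{Strict $k$-convexity of viscosity solutions}

As in \cite{U88,Mooney,LT}, regularity will follow from a strict convexity property, which here means the existence of a comparison function $w$. Our solutions are not convex, so we cannot work along a line segment as in \cite{LT}. We combine mollification with an Aleksandrov-Bakelman-Pucci argument. In this section $m\ge3$, and
\[
\kappa=2-\frac2m,\qquad d=n-k+1,\qquad p=\frac{(k-1)m}2 .
\]

\begin{lemm}\label{strict}
Let $u$ be a viscosity solution of \eqref{visc} near $\overline B_2$, with $f$ positive and Lipschitz. Assume that $u\in C^{1,\alpha}(\overline B_2)$ for some $\alpha>1-\frac2m$, or that $u\in W^{2,p}(B_2)$. Then there is an admissible $w\in C^\infty(\overline B_1)$ with $w<u$ on $\partial B_1$ and $w(0)>u(0)$.
\end{lemm}

The proof compares two bounds for the Hausdorff content
\[
\mathcal H^d_\infty(E)=\inf\Big\{\sum_ir_i^d:E\subset\bigcup_iB_{r_i}(z_i)\Big\}.
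\]

\subsection{The set where $\Delta u$ is large}

By Lemma \ref{approx}, $u$ is subharmonic, so $\Delta u$ is a nonnegative measure. For $x\in B_1$ and $0<\epsilon<\frac12$, let
\[
\mathcal M_\epsilon(x)=\sup_{0<r\le\epsilon}r^{\frac2m-n}\,\Delta u\big(B_r(x)\big).
\]

\begin{lemm}\label{upper}
Let $u$ be as in Lemma \ref{strict}, and let $\delta_0,\eta>0$. If $\epsilon$ is small enough, then
\[
\mathcal H^d_\infty\big(\{\mathcal M_\epsilon>\delta\}\big)\le\eta\,\delta^{-p}\qquad\text{for all }\delta\ge\delta_0 .
\]
\end{lemm}

\begin{proof}
If $u\in C^{1,\alpha}$, testing against a cutoff function gives $\Delta u(B_r(x))\le Cr^{n-1+\alpha}$. Hence $\mathcal M_\epsilon\le C\epsilon^{\alpha-1+2/m}$, and the set is empty for small $\epsilon$.

If $u\in W^{2,p}$, let $\zeta=(\Delta u-H)_+$, where $H$ is so large that $\|\zeta\|_{L^p(B_2)}$ is as small as we wish. Take $\epsilon$ with $|B_1|H\epsilon^{2/m}\le\delta_0/2$. Each point of the set is then the center of a ball $B_r$, $r\le\epsilon$, with $\int_{B_r}\zeta\ge\frac\delta2r^{n-2/m}$. By H\"older's inequality,
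\[
\int_{B_r}\zeta^p\ge c\,\delta^pr^{n-2p/m}=c\,\delta^pr^d .
\]
Vitali's covering lemma bounds the content by $C\delta^{-p}\int_{B_2}\zeta^p$.
\end{proof}

\subsection{The contact set}

\begin{lemm}\label{lower}
Let $\phi\in C^2(\overline B_1)$ satisfy $\phi(0)=-1$ and $\phi\ge0$ on $\partial B_1$. Let $E$ be the set of points at which $\phi(z)-\xi\cdot z$ attains its minimum over $\overline B_1$, for some $|\xi|\le\frac12$. Suppose that at each point of $E$, at most $k-1$ eigenvalues of $D^2\phi$ exceed $H$. Then $\mathcal H^d_\infty(E)\ge c(n,H)>0$.
\end{lemm}

\begin{proof}
The set $E$ is compact in $B_1$, and $D\phi(E)=\overline B_{1/2}$. On $E$ we have $D^2\phi\ge0$ and $\det D^2\phi\le H^d\sigma_{k-1}(D^2\phi)$. By the area formula,
\begin{equation}\label{abp}
|B_{1/2}|\le H^d\sum_{|J|=k-1}\int_E\det(\phi_{ij})_{i,j\in J}\,dz .
\end{equation}

Fix $J$, and let $\Pi$ be a $(k-1)$-plane on which the coordinates $z_j$, $j\notin J$, are constant. A point $z\in E\cap\Pi$ minimizes $\phi-\xi_J\cdot z_J$ over $\overline B_1\cap\Pi$, where $\xi_J=D_J\phi(z)$ and $|\xi_J|\le\frac12$. The minimum value is a concave function of $\xi_J$. Wherever it is differentiable the minimizer is unique, and this is the case for almost every $\xi_J$. By the area formula on $\Pi$, the integral of $\det(\phi_{ij})_{i,j\in J}$ over $E\cap\Pi$ is at most $C(n)$.

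By Fubini's theorem, the integral over $E\cap B_r(z_0)$ is at most $C(n)r^d$, for any ball $B_r(z_0)$. Summing over a covering of $E$ and using \eqref{abp} gives the result.
\end{proof}

\subsection{Proof of Lemma \ref{strict}}

\begin{proof}
Let $g_0>0$ be a lower bound for $g$ near $\overline B_2$. Constants in this proof depend only on $n$, $k$, $l$ and $g_0$. Let $u_\epsilon$ be the radial mollification of $u$ at scale $\epsilon$. The set $\{A\in\Gamma_k:F(A)\ge g_0\}$ is closed and convex. Hence Lemma \ref{approx} and Jensen's inequality give
\begin{equation}\label{moll1}
D^2u_\epsilon\in\Gamma_k,\qquad F(D^2u_\epsilon)\ge g_0\qquad\text{in }B_1 .
\end{equation}
By the mean value formula, $0\le(u_\epsilon-u)(x)\le C\int_0^\epsilon r^{1-n}\Delta u(B_r(x))\,dr$. Therefore
\begin{equation}\label{moll2}
0\le u_\epsilon-u\le C\epsilon^\kappa\mathcal M_\epsilon,\qquad\Delta u_\epsilon\le C\epsilon^{-2/m}\mathcal M_\epsilon .
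\end{equation}

Assume $\epsilon^2<g_0/2$. By Lemma \ref{dirichlet}, there is a smooth admissible $w$ with
\[
F(D^2w)=\epsilon^2\quad\text{in }B_1,\qquad u-\epsilon^2\le w<u\quad\text{on }\partial B_1 .
\]
As $u-w$ has no interior maximum, $w\ge u-\epsilon^2$ in $B_1$. We claim that $w(0)>u(0)$ when $\epsilon$ is small. Suppose instead that $w(0)\le u(0)$, and put
\[
v=1+\epsilon^{-\kappa}(u_\epsilon-w).
\]
Then $v(0)\ge1$, and $v\le2+C\mathcal M_\epsilon$ by \eqref{moll2}.

Let $x_1$ maximize $(1-|x|)^{d/p}v(x)$ over $\overline B_1$. Put $K=v(x_1)$, $R=\frac12(1-|x_1|)$ and $L=2^{d/p}$. Then
\begin{equation}\label{pick}
K\ge1,\qquad K^pR^d\ge2^{-d},\qquad v\le LK\quad\text{on }\overline B_R(x_1).
\end{equation}
The function $\phi(z)=L|z|^2-v(x_1+Rz)/K$ satisfies $\phi(0)=-1$ and $\phi\ge0$ on $\partial B_1$. Let $E$ be its contact set as in Lemma \ref{lower}. For $z\in E$ and $x=x_1+Rz$, comparison with the value at $0$ gives $v(x)\ge K/2$. Moreover, $D^2\phi(z)\ge0$ and
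\begin{equation}\label{contact}
D^2w(x)=D^2u_\epsilon(x)+\epsilon^\kappa KR^{-2}\left(D^2\phi(z)-2LI\right).
\end{equation}

\textbf{Claim 1}: $\mathcal H^d_\infty(E)\ge c$.

Choose $H$ so large that $HQ-2LI\in\Gamma_k$ for every orthogonal projection $Q$ of rank $k$. If $k$ eigenvalues of $D^2\phi(z)$ exceeded $H$, then $D^2\phi(z)-2LI$ would lie in $\Gamma_k$. By \eqref{contact}, \eqref{conc} and \eqref{moll1}, we would have $F(D^2w(x))\ge g_0$, which is false. So Lemma \ref{lower} applies.

\textbf{Claim 2}: $\mathcal M_\epsilon>\delta_0K$ on $x_1+RE$, for a constant $\delta_0>0$.

If $K\ge8$, this follows from $K/2\le v\le2+C\mathcal M_\epsilon$. If $K<8$, then $R\ge c$ by \eqref{pick}, and \eqref{contact} gives $D^2w\ge D^2u_\epsilon-C_2\epsilon^\kappa I$ at $x$. Were $D^2u_\epsilon-2C_2\epsilon^\kappa I$ in $\Gamma_k$, then \eqref{conc} would give $F(D^2w)\ge\frac12F(D^2u_\epsilon)>\epsilon^2$. So it is not, and Lemma \ref{q}(3) gives $q_k(D^2u_\epsilon)\le C\epsilon^\kappa$. By Lemma \ref{q}(1) and \eqref{moll1},
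\[
\Delta u_\epsilon(x)\ge c\,\epsilon^{-\kappa/(m-1)}=c\,\epsilon^{-2/m}.
\]
Thus $\mathcal M_\epsilon(x)\ge c$ by \eqref{moll2}, and the claim follows.

\medskip
Given $\eta>0$, take $\epsilon$ as in Lemma \ref{upper}. The two claims and \eqref{pick} give
\[
c\le\mathcal H^d_\infty(E)\le R^{-d}\eta\,(\delta_0K)^{-p}\le2^d\delta_0^{-p}\eta .
\]
For small $\eta$ this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{reg}}

\begin{proof}
Let $\overline B_{3r}(x_0)\subset\Omega$, and let $u_j$ be the approximations from Lemma \ref{approx} on $B_{2r}(x_0)$. By Lemma \ref{gradient}, $|Du_j|\le C$ in $B_r(x_0)$.

In case (1), Theorem \ref{pure}, after scaling, bounds $D^2u_j$ on $B_{r/2}(x_0)$. In cases (2) and (3), apply Lemma \ref{strict} to $r^{-2}u(x_0+rx)$. This gives a smooth admissible $w$ on $\overline B_r(x_0)$ and numbers $s,\delta>0$ such that
\begin{equation}\label{barrier}
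w<u\quad\text{on }\partial B_r(x_0),\qquad w>u+\delta\quad\text{on }\overline B_s(x_0).
\end{equation}
The same inequalities hold with $u_j$ in place of $u$ for large $j$. Theorem \ref{main} then bounds $D^2u_j$ on $B_s(x_0)$, uniformly in $j$.

In every case, the matrices $D^2u_j$ stay in a fixed compact subset of $\Gamma_k$ near $x_0$. There the equation is concave and uniformly elliptic. The Evans-Krylov theorem and its version for H\"older right-hand sides \cite[Chapters 6 and 8]{CC} give a uniform $C^{2,\beta_0}$ bound on a smaller ball, for some $\beta_0>0$. Each first derivative of $u_j$ now solves a linear equation with H\"older coefficients and bounded right-hand side. The $W^{2,q}$ estimates give a uniform $C^{2,\beta}$ bound for every $\beta<1$, and this bound passes to $u$. If $f\in C^{1,1}$, Schauder theory gives $u\in C^{3,\beta}_{\rm loc}$.

It remains to check the dependence of the bound in cases (2) and (3). Suppose that solutions $u^i$, with right-hand sides $f^i$, have uniformly controlled data, while $\|u^i\|_{C^{2,\beta}(\overline{\Omega'})}\to\infty$. By Lemmas \ref{gradient} and \ref{approx}, the $u^i$ are locally uniformly Lipschitz. Along a subsequence, $u^i\to u$ and $f^i\to f$ locally uniformly. The limit $u$ is a viscosity solution, and it satisfies (2) or (3) locally. So each $x_0\in\overline{\Omega'}$ has a function $w$ with \eqref{barrier}, and the same $w$, $s$, $\delta$ work for $u^i$ when $i$ is large. The argument above bounds $u^i$ in $C^{2,\beta}$ on a fixed ball around $x_0$. Finitely many such balls cover $\overline{\Omega'}$, which is a contradiction.
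\end{proof}

\section{Examples}\label{examples}

This section justifies the sharpness statements in the introduction.

\subsection{Exponential growth}

Let $l\ge1$. Exponential growth is known for the planar Monge-Amp\`ere equation, cf.\ \cite{WY2}, and we transplant it to the quotient equation. For $0<\epsilon<1$ and $|x_2|<\pi/2$, put
\[
S=\sqrt{x_1^2+\epsilon^2\cos^2x_2},\qquad V=x_1\operatorname{arcsinh}\frac{x_1}{\epsilon\cos x_2}-S .
\]
Then $V_1=\operatorname{arcsinh}\frac{x_1}{\epsilon\cos x_2}$ and $V_2=S\tan x_2$, so
\[
V_{11}=\frac1S,\qquad V_{12}=\frac{x_1\tan x_2}S,\qquad V_{22}=\frac S{\cos^2x_2}-\frac{\epsilon^2\sin^2x_2}S .
\]
Thus $V$ is convex, $\det D^2V=1$ and $DV(0)=0$.

Let $c_0=\sqrt{n(n-1)/(kl)}\ge1$, and let $U=\frac12|x|^2+c_0V(x_1,x_2)$ in $B_1$. The eigenvalues of $D^2U$ are $(1+\mu_1,1+\mu_2,1,\dots,1)$ with $\mu_1\mu_2=c_0^2$. For $j\ge1$,
\[
\sigma_j(D^2U)=\binom{n-1}{j-1}\left(\mu_1+\mu_2+\frac nj+\frac{j-1}{n-1}c_0^2\right).
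\]
The last factor equals $\mu_1+\mu_2+\frac{n(k+l-1)}{kl}$ both for $j=k$ and for $j=l$. So $U$ solves \eqref{eqn} with the constant $f=\binom{n-1}{k-1}/\binom{n-1}{l-1}$.

For $0<r<1$, take $\epsilon=e^{-1/r}$, and set
\[
u(x)=r^2\big(U(x/r)-U(0)\big),\qquad w=\frac{r^2}4,\qquad\Omega=B_r .
\]
Then $u\ge\frac12|x|^2$, so $w\le u$ on $\partial\Omega$. Also $|Du|\le Cr\left(1+\log\frac1\epsilon\right)\le C$, uniformly in $r$. At the origin,
\[
u_{11}\ge e^{1/r}=\exp\left(\tfrac12(w-u)^{-1/2}\right).
\]

\subsection{The hypotheses on $f$}

Let $l\ge1$, $\Omega=B_1$ and $w=\frac18$. Consider
\[
u=\chi(x_1)+\frac12\sum_{i\ge2}x_i^2,\qquad\chi(0)=\chi'(0)=0,\qquad\chi''\ge\frac14 .
\]
Then $w\le u$ on $\partial\Omega$ and $(w-u)(0)=\frac18$. Moreover,
\[
\frac{\sigma_k}{\sigma_l}(D^2u)=\Phi\left(\frac1{\chi''}\right),\qquad\Phi(s)=\frac{\binom{n-1}{k-1}+s\binom{n-1}k}{\binom{n-1}{l-1}+s\binom{n-1}l},
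\]
and $\Phi$ is smooth and positive on $[0,\infty)$.

First let $1/\chi''=(x_1^2+\epsilon^2)^{\alpha/2}$ with $0<\alpha<1$. As $\epsilon\to0$, the right-hand side stays bounded in $C^\alpha$ and bounded away from zero, and $Du$ stays bounded. But $u_{11}(0)=\epsilon^{-\alpha}$.

Next define $\chi$ by $\frac13(\chi')^3+\epsilon\chi'=x_1$. Then $u$ solves \eqref{eqn} with $f=\Phi(u_1^2+\epsilon)$. As $\epsilon\to0$, the gradient $Du$ stays bounded, and $f$ is uniformly smooth and positive on the relevant range. But $u_{11}(0)=1/\epsilon$.

\subsection{The exponents in Theorem \ref{reg}}

We recall the examples of \cite{P,U90,Lu}. Let $m\ge3$, $\kappa=2-\frac2m$, $r=|(x_2,\dots,x_k)|$ and $u=(1+x_1^2)r^\kappa$. For small $|x_1|$ the function $u$ is convex. Where $r>0$, a direct computation gives
\[
\sigma_j(D^2u)=r^{-2j/m}\left(a_j(x_1)+b_j(x_1)r^2\right),\qquad0\le j\le k,
\]
with polynomials $a_j$ and $b_j$. Near $x_1=0$ we have $a_j>0$ for $j<k$, while $a_k=0$ and $b_k>0$. Thus $\sigma_k/\sigma_l=b_k/(a_l+b_lr^2)$ is smooth and positive near the origin.

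At points of $\{r=0\}$, no $C^2$ function touches $u$ from above. A function touching from below has nonpositive Hessian on an $(n-k+1)$-dimensional subspace, so it is not admissible. Hence $u$ is a viscosity solution. It belongs to $C^{1,1-2/m}$, and to $W^{2,p}$ for every $p<\frac{(k-1)m}2$, but it is not $C^2$.

\end{document}
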